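\documentclass{article}
\usepackage{times, amsmath, amsthm, amssymb}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{df}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\mO}{\mathcal{O}}
\newcommand{\mI}{\mathcal{I}}
\newcommand{\mY}{\mathcal{Y}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\Dl}{\mathbb{D}_{\log}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\pH}{{}^{p}\!H}
\newcommand{\pD}{{}^{p}\!D}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Sol}{Sol}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}
\title{The $V$-filtration for all finitely generated unit $F$-modules}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Fix a smooth divisor $Z$ in a smooth variety of characteristic $p$. Stadnik constructed a $V$-filtration on the unit $F$-crystals that are tamely ramified along $Z$. It is extended here to every locally finitely generated unit $F$-module, whatever its support, singularities and ramification. After one finite base change the filtration is compatible with all further ones. Its graded pieces then compute the zeroth perverse cohomology of the full nearby and vanishing cycles, wild monodromy included. Over a base of any dimension, every such module is shown to acquire good reduction after an alteration.
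\end{abstract}

\tableofcontents

\section{Introduction}

Over the complex numbers every holonomic $\bD$-module has a $V$-filtration along a smooth divisor $t=0$, by theorems of Kashiwara and Malgrange (\cite{Kas}, \cite{Mal}). The filtration is determined by a finiteness condition and by the action of $t\partial_t$ on its graded pieces. For regular modules these pieces correspond to nearby and vanishing cycles.

In characteristic $p$ the Riemann-Hilbert correspondence of Emerton and Kisin \cite{EK} relates locally finitely generated unit (lfgu) $F$-modules to perverse $\bF_p$-sheaves. Stadnik \cite{Sta} proposed axioms for a $V$-filtration in this setting. He proved existence for $j_*E$, where $j$ is the inclusion of the complement of a smooth divisor $Z$ and $E$ is a unit $F$-crystal tamely ramified along $Z$. He also identified $\Gr^0$ with the underived, tame, unipotent nearby cycles. This paper removes both hypotheses on $E$, allows modules that are not of the form $j_*E$, and treats the wild nearby cycles. The main results are the following.

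\medskip
\noindent\textbf{Theorems \ref{mainthm}, \ref{stablethm}, \ref{compthm} and \ref{goodthm}.} Let $M$ be any lfgu module on a smooth variety $X$.
\begin{enumerate}
\item $M$ has a unique $V$-filtration (Definition \ref{vdef}) along any smooth divisor $Z$. Its jumps lie in $\frac1N\bZ$ for some $N$ prime to $p$. One has $F(V^r)\subset V^{pr}$, and $F_Z^*\Gr^r\cong\Gr^{pr}$ for $r\in\bZ_{(p)}$. The module $\Gr^0M$ is lfgu on $Z$.
\item Let $Z$ be the zero fibre of a smooth function $t$. Then $\bigoplus_{0\le r<1}\Gr^rM$ and $\bigoplus_{-1\le r<0}\Gr^rM$ correspond to $\pH^0$ of the tame nearby and vanishing cycles of $\Sol M$. For every sufficiently ramified covering $C$ of the $t$-line, the full nearby and vanishing cycles satisfy
$$\pH^0\psi(\Sol M)\cong \Sol_Z(\Gr^0M_C),\qquad \pH^0\phi(\Sol M)\cong \Sol_Z(\Gr^{-1}M_C).$$
In particular these perverse sheaves are constructible, and inertia acts on them through a finite group.
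\item Let $X\to S$ be any smooth morphism to a smooth connected variety. After an alteration of $S$, the generic fibre of $M$ extends uniquely to an lfgu module that is flat over $S$ and locally finitely generated over $\bD_{X/S}$.
\end{enumerate}

For tame crystals the filtration is Stadnik's (\ref{tamepro}). In general it need not be separated, and $V^0$ is finitely generated over logarithmic differential operators rather than over $\mO_X$. Both features are familiar from characteristic zero. Some change in the axioms is unavoidable: Proposition \ref{counter} gives a crystal on the punctured line for which Stadnik's full list cannot be satisfied. Likewise, part 2 concerns only $\pH^0$, because the whole nearby cycles complex need not be constructible (\ref{nonconstr}).

The closest earlier work, apart from \cite{Sta}, is the following. St\"abler (\cite{St1}, \cite{St2}, \cite{St3}) studied test module filtrations and their graded pieces. These recover Stadnik's filtration for tame crystals, but do not in general exhaust a unit $F$-module. Bitoun \cite{Bi}, following Musta\c{t}\u{a} \cite{Mu}, viewed the eigenvalues of the Euler operators as $p$-adic integers. He proved that for the graph module of a function they are finite in number and rational. Takeuchi \cite{Ta} extended this to all lfgu modules, and Lemma \ref{rational} is a form of his theorem. He does not construct a $V$-filtration. He announces work with Kato and Quinlan-Gallego on an analogue of the Kashiwara-Malgrange theorem, which may overlap with the tame half of part 2. For finite coefficients prime to $p$, an analogue of the base change theorem \ref{stablethm} appears in work of T.~Saito \cite{Sa}. Part 3 is in the spirit of Orgogozo's theorem \cite{Or}.

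Section two collects preliminaries. Section three proves a bound on lengths that is uniform under all base changes, and then builds the filtration by descent from a Kummer covering, as Stadnik does. In section four the same bound controls wild coverings. Section five treats general bases by geometric invariant theory.

\medskip
\noindent\textbf{Generalizations.} Functions with singular zero fibre are covered by the graph embedding; see \ref{graph}.

\section{Preliminary Information}

The ground field $k$ is algebraically closed of characteristic $p>0$, and $q=p^e$ denotes a power of $p$. The variety $X$ is smooth of pure dimension $d$, possibly disconnected. The smooth divisor $i:Z\to X$ has ideal $\mI$ and complement $j:U\to X$. All modules are quasi-coherent.

\subsection{Unit $F$-modules and the Riemann-Hilbert correspondence}

\begin{df} A unit $F$-module is an $\mO_X$-module $M$ with a $p$-linear map $F$ whose linearization $F^*M\to M$ is bijective. It is lfgu if it is locally finitely generated over $\mO_X[F]$, and a crystal if it is $\mO_X$-coherent. For a submodule $W\subset M$, the module $F^{e*}W$ is identified with $\mO_X\cdot F^e(W)\subset M$.
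\end{df}

The ring of differential operators $\bD=\bigcup_q\mathcal{E}nd_{\mO_X^q}(\mO_X)$ acts on a unit $F$-module by $P(aF^em)=P(a)F^em$, for $P$ linear over $\mO_X^q$.

\begin{thm}\label{facts} (\cite{Lyu}, \cite[\S\S5--6]{EK}, \cite{Ha})
\begin{enumerate}
\item The lfgu modules form an abelian category. It is stable under unit submodules, under $j_*j^*$, and under pull back along morphisms of smooth varieties.
\item An lfgu module $M$ on $\Spec R$ has a root, that is, a finitely generated $R$-submodule $W$ with $W\subset F^*W$ and $M=\bigcup_eF^{e*}W$. There is an exact sequence $0\to R[F]\otimes_RW\to R[F]\otimes_RW\to M\to0$.
\item An lfgu module has finite length over $\bD$. The map $M'\mapsto F^*M'$ is an automorphism of its ordered set of $\bD$-submodules.
\item The functor $i_+$ identifies lfgu modules on $Z$ with lfgu modules supported on $Z$. If $\mI=(t)$, its inverse sends $T$ to $T[t]=\ker(t:T\to T)$ with Frobenius $t^{p-1}F$.
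\end{enumerate}
\end{thm}

Gabber \cite{Ga} defined a perverse $t$-structure on complexes of \'etale $\bF_p$-sheaves, constructible or not. A bounded below complex $K$ lies in $\pD^{\ge a}$ if and only if
$$H^m_{\bar z}(K)=0\quad\text{for all points $z$ and all } m<a-\dim\overline{\{z\}}.$$
Here $H^m_{\bar z}$ is the cohomology of the strict localization at $z$ with support in its closed point.

\begin{thm}\label{rh} \cite[\S\S9, 11]{EK} The functor
$$\Sol_X(M)=R\mathcal{H}om_{\mO_{X_{\acute et}}[F]}(M,\mO_{X_{\acute et}})[d]$$
is an exact anti-equivalence from lfgu modules to constructible perverse $\bF_p$-sheaves. It takes direct image along a closed immersion to direct image, $j_*j^*$ to $j_!j^{-1}$, and pull back along a flat quasi-finite map to pull back.
\end{thm}

\subsection{Euler operators}

A \emph{chart} is an open set $\Spec R\subset X$ with \'etale coordinates $t,x_1,\dots,x_n$ such that $\mI=(t)$. On a chart, ``torsion'' means $t$-power torsion. Every element of a unit $F$-module is uniquely a sum $\sum t^ax^bF^e(m_{a,b})$ with $0\le a<q$ and $b\in[0,q)^n$.

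Let $\Dl\subset\bD$ be the ring of operators preserving all powers of $\mI$. On a chart it is free over $R$ on the operators $t^a\partial_t^{[a]}\partial_x^{[b]}$. The operators sending each $\mI^a$ into $\mI^{a+1}$ form the ideal $t\Dl=\Dl t$.

For a function $\rho:\bZ_p\to\bF_p$ of period $q$, let $\rho(\theta)$ be the $R^q$-linear operator that multiplies $t^ax^b$ by $\rho(a)$. These are the \emph{Euler operators}. They are spanned by the operators $\binom{\theta}{a}=t^a\partial_t^{[a]}$. Evaluation on monomials gives
\begin{equation}\label{shift}
\rho(\theta)\,t=t\,\rho(\theta+1),\qquad \rho(\theta)\,\partial_t^{[a]}=\partial_t^{[a]}\,\rho(\theta-a),
\end{equation}
and, on a unit $F$-module,
\begin{equation}\label{frob}
\rho(\theta)F(m)=F(\rho(p\theta)m),\qquad \partial_x^{[b]}F(m)=F(\partial_x^{[b/p]}m).
\end{equation}
The last expression means $0$ unless $p\mid b$. Since $\rho(\theta)$ acts on $\mI^a/\mI^{a+1}$ by $\rho(a)$, its class in $\Dl/\mI\Dl$ is central and independent of the chart.

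\begin{df} Let $\Sigma\subset\bZ_p$ be finite. A module $G$ over the Euler operators \emph{has exponents in $\Sigma$} if it is killed by each $\rho(\theta)$ with $\rho|_\Sigma=0$. Equivalently, $G=\bigoplus_{\alpha\in\Sigma}G_\alpha$, where $\rho(\theta)$ acts on $G_\alpha$ by $\rho(\alpha)$.
\end{df}

This property passes to subquotients. It passes to extensions because $\rho=\rho^p$. By \eqref{shift}, multiplication by $t$ raises exponents by one.

\begin{lem}\label{morita} Let $M$ be a $\bD$-module on a chart, and let $\epsilon_a$ be the Euler operator given by the indicator function of $a+q\bZ_p$.
\begin{enumerate}
\item For $0\le a<q$ the map $t^a:\epsilon_0M\to\epsilon_aM$ is bijective, with inverse $\partial_t^{[a]}$.
\item $M[t^c]$ has exponents in $\{-c,\dots,-1\}$. If $M$ is torsion then $tM=M$. In particular, a $\bD$-module killed by a power of $t$ is zero.
\item A $\Dl$-submodule $G\subset M$ is a $\bD$-submodule if and only if $G/tG$ has exponent $0$.
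\end{enumerate}
\end{lem}
\begin{proof}
1. This amounts to identities between operators on $R$, which are checked on monomials.

2. By part 1, $t$ is injective on $\epsilon_aM$ for $0\le a<q-1$. As $q$ is arbitrary, $M[t]$ has exponent $-1$. The map $t^{c-1}$ embeds $M[t^c]/M[t^{c-1}]$ in $M[t]$, which gives the first claim. If $t^cm=0$ and $q>c$, it follows that $\epsilon_0m=0$, so $m\in tM$ by part 1.

3. If $G$ is a $\bD$-submodule, then $\binom{\theta}{a}G=t^a\partial_t^{[a]}G\subset tG$ for $a>0$. Conversely, suppose $G/tG$ has exponent $0$. For $0<a<q$ one gets $\epsilon_aG=\epsilon_atG=t\epsilon_{a-1}G$, so $G=\bigoplus_{a<q}t^a\epsilon_0G$. Since $\partial_t^{[c]}t^a\epsilon_0=\binom act^{a-c}\epsilon_0$ for $c<q$, the module $G$ is stable under every $\partial_t^{[c]}$.
\end{proof}

For a torsion lfgu module $T$ on a chart, let $\ell(T)$ be the length of $T[t]$ over $\bD_Z$, which acts through the $\partial_x^{[b]}$. This is the action attached to the Frobenius $t^{p-1}F$, whose $e$-th power is $t^{q-1}F^e$. So $\ell(T)$ is finite by \ref{facts}. It vanishes only for $T=0$, and it is additive in exact sequences by \ref{morita}(2).

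\subsection{The minimal submodule}

When $M=j_*j^*M$, the following submodule is the usual intermediate extension.

\begin{lem}\label{minimal} An lfgu module $M$ has a smallest $\bD$-submodule $L(M)$ such that $M/L(M)$ is supported on $Z$. It is a unit submodule, $L(L(M))=L(M)$, and its formation commutes with restriction to open sets. The map $L(M)\to L(j_*j^*M)$ is surjective, and it is bijective modulo $\mI$.
\end{lem}
\begin{proof}
The $\bD$-submodules with quotient supported on $Z$ are closed under finite intersections, and they are permuted by $F^*$. By \ref{facts}(3) there is a smallest one, and it is fixed by $F^*$. Minimality gives $L(L(M))=L(M)$.

Let $M'$ be such a submodule on an open set $u:X'\to X$. It extends to $X$ as the kernel of $M\to u_*(u^*M/M')$. This proves compatibility with restriction.

Images and preimages under $M\to j_*j^*M$ preserve the class of submodules considered, so $L(M)$ maps onto $L(j_*j^*M)$. The kernel is a torsion $\bD$-module. It therefore lies in $\mI L(M)$ by \ref{morita}(2).
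\end{proof}

\section{The $V$-filtration for unit $F$-modules}

\subsection{Motivating example: an Artin-Schreier covering}

Stadnik's \emph{super-specializing} filtrations are the exhaustive, separated, discrete, left continuous, descending $\bQ$-indexed filtrations by $\mO_X$-submodules with the following properties.
\begin{itemize}
\item $V^0$ is $\mO_X$-coherent.
\item $F(V^r)\subset V^{pr}$, and $F_Z^*\Gr^r\cong\Gr^{pr}$ whenever $\Gr^r\ne0$.
\item For $r\neq-1$, one has $\mI V^r=V^{r+1}$, and $t:\Gr^r\to\Gr^{r+1}$ is bijective.
\end{itemize}
His theorem becomes false if the word ``tame'' is simply deleted.

\begin{pro}\label{counter} Let $M$ be free over $k[t^{\pm1}]$ on $u_1,u_2,z$, with $Fu_1=u_1$, $Fu_2=u_2$ and $Fz=z+t^{-1}u_1$. Then $M$ has no super-specializing filtration along $t=0$.
\end{pro}
\begin{proof}
Suppose there is one, and put $v(m)=\max\{r:m\in V^r\}$ for $m\ne0$. By left continuity, $tV^r=V^{r+1}$ also for $r=-1$. Thus $v(tm)=v(m)+1$ and $v(Fm)=pv(m)$. The $k[t]$-module $V^0$ is free of rank $3$, so $\sum_{r\in\bQ/\bZ}\dim\Gr^r=3$.

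On the $F$-stable space $ku_1+ku_2$ the function $v$ takes finitely many values, hence only the value $0$. So $\dim\Gr^0\ge2$. From $v(Fz-z)=-1$ one gets $v(z)=-1/p$. Hence $\Gr^{-1/p}\neq0$, and $\dim\Gr^{-1/p}=\dim\Gr^{-1}\ge2$. The sum is then at least $4$, a contradiction.
\end{proof}

In this example, applying Euler operators to $z=F^ez-\sum_{a<e}t^{-p^a}u_1$ produces every $t^{-p^a}u_1$. So $\Dl z$ contains $k[t^{\pm1}]u_1$. The filtration constructed below is
$$V^rM=k[t^{\pm1}]u_1\oplus t^{\lceil r\rceil}\big(k[t]u_2\oplus k[t]z\big).$$
It is not separated, just as the Kashiwara-Malgrange filtration of the complex connection $e^{1/t}$ is not.

\subsection{Definition and uniqueness}

\begin{df}\label{vdef} A \emph{$V$-filtration} on $M$ along $Z$ is an exhaustive descending $\bQ$-indexed filtration by $\Dl$-submodules such that:
\begin{enumerate}
\item[(V1)] For some $N$ prime to $p$, $V^r=V^{\lceil Nr\rceil/N}$ for all $r$.
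\item[(V2)] $V^0$ is locally finitely generated over $\Dl$.
\item[(V3)] $\mI V^r\subset V^{r+1}$, with equality for $r\ge0$.
\item[(V4)] For $r\in\frac1N\bZ$, the module $\Gr^r=V^r/V^{>r}$ has exponent $r\in\bZ_p$. That is, $t^a\partial_t^{[a]}$ acts on it by $\binom ra$ for every $a$.
\end{enumerate}
\end{df}

The classical uniqueness argument applies.

\begin{pro}\label{unique} A $\bD$-linear map $u:M\to M'$ between modules with $V$-filtrations satisfies $u(V^rM)\subset V^rM'$. In particular, a $V$-filtration is unique.
\end{pro}
\begin{proof}
Work on a chart. By (V2), $u(V^0M)\subset V^{-c}M'$ for some $c$. By (V3), $u(V^aM)\subset V^rM'$ for a large integer $a$. Let $m\in V^rM$, and choose $r'\le r$ with $u(m)\in V^{r'}M'$. Consider the module over the Euler operators generated by $u(m)$ in $M'/V^rM'$. It is a subquotient of $V^rM/V^aM$ and a submodule of $V^{r'}M'/V^rM'$. Its exponents therefore lie in a finite subset of $[r,a)$ and also in a finite subset of $[r',r)$. Hence it is zero.
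\end{proof}

\subsection{Existence for lfgu modules}

\subsubsection{A bound that is uniform under base change}

The first lemma is Anderson's contraction argument \cite{An}.

\begin{lem}\label{anderson} Let $R$ be smooth over a perfect field $K$, with \'etale coordinates $y_1,\dots,y_m$. Let $M$ be a unit $F$-module with a root. Define maps $\kappa_b:M\to M$ by $u=\sum_{b\in[0,p)^m}y^bF(\kappa_bu)$. There is a finite dimensional $K$-subspace $H\subset M$, stable under all $\kappa_b$, such that each $u\in M$ is sent into $H$ by all sufficiently long words in the $\kappa_b$. Consequently $M$ is the increasing union of the spaces $H_e=\bigoplus_{b\in[0,q)^m}y^bF^e(H)$.
\end{lem}
\begin{proof}
A root $W$ is stable under the $\kappa_b$, and words of length $e$ send $F^{e*}W$ into $W$. Fix algebra generators $g_1,g_2,\dots$ of $R$ and module generators $w_l$ of $W$. Let $W_c$ be the span of the elements $g^aw_l$ with all entries of $a$ at most $c$. Choose $c_0$ with $\kappa_bW_{p-1}\subset W_{c_0}$ for all $b$. Since $\kappa_b(g^pu)=g\kappa_b(u)$ for $g\in R$, one has $\kappa_bW_c\subset W_{\lfloor c/p\rfloor+c_0}$. Take $H=W_{2c_0}$.
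\end{proof}

\begin{df} A \emph{covering} is a smooth connected affine curve $C$ with a generically \'etale map $t:C\to\bA^1$ and an \'etale coordinate $s$, such that $s$ and $t$ vanish at one and the same point only. The \emph{Kummer covering} of degree $N$, for $p\nmid N$, is $\bA^1$ with $t=s^N$.
\end{df}

Suppose $Z$ is the zero fibre of a smooth function $t$, as on a chart. Then $X_C=X\times_{\bA^1}C$ is smooth, and $s=0$ defines a copy of $Z$ in it. Write $M_C$ for the pull back of $M$, and $X_N$, $M_N$ in the Kummer case. A chart $(t,x)$ gives a chart $(s,x)$.

The counting in the next proof follows the idea of Bavula's and Lyubeznik's bounds for the length of a holonomic module (\cite{Ba}, \cite{Lyu2}).

\begin{pro}\label{bound} Let $M=M[1/t]$ be an lfgu module on a chart. There is an integer $h$ with the following property. For every covering $C$ and every $\mO_{X_C}$-submodule $G\subset M_C$ stable under the $\partial_x^{[b]}$, the $\bD_Z$-module $G/sG$ has length at most $h$.
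\end{pro}
\begin{proof}
Apply \ref{anderson} with the coordinates $(t,x)$, and put $h=\dim_kH$. Then $M_C$ is the increasing union of the modules
$$B_e=\sum_{b\in[0,q)^n}\mO(C)[1/s]\cdot x^bF^e(H).$$
Localized at the point $s=0$ of $C$, the module $B_e$ becomes a $k(C)$-vector space of dimension at most $hq^n$. In a torsion-free module over a discrete valuation ring, elements that are independent modulo the uniformizer are independent. So the image $\overline G_e$ of $G\cap B_e$ in $G/sG$ has dimension at most $hq^n$ over $k$.

Let $A_e$ be the matrix algebra $\mathrm{End}_k(\bigoplus_{b\in[0,q)^n}kx^b)$. Its elements extend uniquely to operators on $\mO_{X_C}$ that are linear over $\mO_{X_C}^q[s]$. These operators are $\mO_{X_C}$-combinations of the $\partial_x^{[b]}$, so they preserve $G$. They also preserve $B_e$. Every finite dimensional $A_e$-module has dimension divisible by $q^n$.

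A strict chain of $\bD_Z$-submodules of length $l$ in $G/sG$ induces, for large $e$, a strict chain of $A_e$-submodules of length $l$ in $\overline G_e$. Hence $lq^n\le hq^n$.
\end{proof}

\subsubsection{Reduction to a Kummer covering}

In the next four lemmas $M$ is an lfgu module on a chart. A \emph{lattice} in $M$ is a finitely generated $\Dl$-submodule $G$ such that $M/G$ is torsion. Any finite set of $\bD$-generators of $M$ generates a lattice. Since $t\Dl=\Dl t$, a finitely generated torsion $\Dl$-module is killed by a power of $t$. So any two lattices satisfy $t^cG'\subset G$ for some $c$.

\begin{lem}\label{rational} (Compare \cite{Bi}, \cite{Ta}.) If $M=M[1/t]$ and $G$ is a lattice, then $G/tG$ has exponents in a finite subset of $\bZ_{(p)}$.
\end{lem}
\begin{proof}
The Euler operators act $\bD_Z$-linearly on $G/tG$. By \ref{bound}, for each $q$ at most $h$ of the idempotents $\epsilon_a$ act nontrivially. So $G/tG$ has exponents in a finite set. Let $\Sigma$ be the set of those that occur.

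By \eqref{frob}, $G'=F^*G$ is a $\Dl$-submodule of $M$, generated by the images under $F$ of generators of $G$. Thus $G'$ is a lattice. Frobenius is faithfully flat, so $F$ embeds $G/tG$ in $F^*(G/tG)=G'/t^pG'$. By \eqref{frob} it multiplies exponents by $p$. But $G'/t^pG'$ is a subquotient of $t^{-c}G/t^cG$ for some $c$. Therefore $p\Sigma\subset\Sigma+\bZ$. For $\alpha\in\Sigma$ it follows that $(p^a-p^b)\alpha\in\bZ$ for some $a\ne b$, and so $\alpha\in\bQ\cap\bZ_p$.
\end{proof}

\begin{lem}\label{shear} A lattice that is a $\bD$-submodule equals $L(M)$. If some lattice $G$ is such that $G/tG$ has exponents in $\{-c,\dots,0\}$, then $L(M)$ is a lattice.
\end{lem}
\begin{proof}
If the lattice $G$ is a $\bD$-submodule, then $G/L(M)$ is a $\bD$-module killed by a power of $t$, hence zero. With \ref{morita}(3), this also settles the case $c=0$.

For $c>0$, let $G'\subset G$ be the preimage of $\bigoplus_{\alpha\ne-c}(G/tG)_\alpha$. It is a lattice, because $tG$ is one and $G'/tG$ is a direct summand of $G/tG$. The module $G'/tG'$ is an extension of $G'/tG$ by $tG/tG'$, and the latter has exponent $-c+1$. Now use induction on $c$.
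\end{proof}

On a Kummer covering one has $M_N=\bigoplus_{0\le a<N}s^aM$, and
\begin{equation}\label{kummer}
\rho(\theta_s)(s^am)=s^a\rho(N\theta_t+a)m\qquad(m\in M).
\end{equation}
The ring $\Dl$ of $X$ embeds in that of $X_N$ by $\rho(\theta_t)\mapsto\rho(\theta_s/N)$. The larger ring is $\sum_{a<N}s^a\Dl=\sum_{a<N}\Dl s^a$.

\begin{lem}\label{reduction} For all sufficiently divisible $N$ prime to $p$, the module $L(M_N)$ is a lattice in $M_N$.
\end{lem}
\begin{proof}
First let $M=M[1/t]$. Take $G$ and $\Sigma$ as in \ref{rational}, and $N$ with $N\Sigma\subset\bZ$. By \eqref{kummer}, $G_N=\bigoplus_{a<N}s^aG$ is a lattice in $M_N$, and $G_N/sG_N$ has exponents in $N\Sigma$. Apply \ref{shear} to $s^{-c}G_N$ for large $c$.

For general $M$, after passing to $X_N$ and renaming, one may therefore assume that $\overline L=L(M[1/t])$ is a lattice. By \ref{minimal} its generators lift to $M$. This gives a lattice $G\subset M$ and an exact sequence
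$$0\to G_{\rm tors}\to G\to\overline L\to0.$$
The descending chain of $\bD_Z$-submodules $M[t]\cap t^aG$ of $M[t]$ is constant for $a\ge c$, say, because $M[t]$ has finite length. Suppose $g\in G$ and $t^{a+1}g=0$, with $a\ge c$. Then $t^ag=t^{a+1}g'$ for some $g'\in G$, so $g-tg'$ is killed by $t^a$. By induction, $G_{\rm tors}\subset G[t^c]+tG$.

Thus $G/tG$ is an extension of $\overline L/t\overline L$ by a quotient of $G[t^c]$. By \ref{morita} it has exponents in $\{-c,\dots,0\}$, and \ref{shear} applies.
\end{proof}

\subsubsection{Existence}

\begin{lem}\label{integral} Suppose $L=L(M)$ is a lattice. For integers $a\ge0$ put
$$V^a=t^aL,\qquad V^{-a}=\{m\in M: t^am\in L\},$$
and let $V^r=V^{\lceil r\rceil}$. This is a $V$-filtration. For $a\ge0$, multiplication by $t^a$ gives isomorphisms $\Gr^0\cong\Gr^a$ and $\Gr^{-1-a}\cong\Gr^{-1}$. For every $a\in\bZ$ one has $F(V^a)\subset V^{pa}$ and $F_Z^*\Gr^a\cong\Gr^{pa}$.
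\end{lem}
\begin{proof}
Properties (V1)--(V3) and the inclusions for $F$ are immediate. The map $t^a:L/tL\to\Gr^a$ is surjective. It is injective because the torsion of $L$ lies in $tL$, by \ref{morita}(2).

The module $T=M/L$ satisfies $tT=T$. So for $a\geq1$ one has $T[t^{a-1}]=t\cdot T[t^a]$, and $t^{a-1}$ identifies $\Gr^{-a}=T[t^a]/T[t^{a-1}]$ with $T[t]$. Now (V4) follows from \ref{morita}.

The module $\Gr^0=i^*L$ is a unit $F$-module, and $Ft^a=t^{pa}F$. This proves the last claim for $a\ge0$. For $a>0$, flatness of Frobenius gives $F^*(T[t^a])=T[t^{pa}]$. Reducing modulo $t$ yields $F_Z^*\Gr^{-a}\cong\Gr^{-pa}$.
\end{proof}

\begin{thm}\label{mainthm} (Main Theorem) Every lfgu module $M$ on $X$ has a unique $V$-filtration along $Z$. It has the following properties.
\begin{enumerate}
\item $F(V^r)\subset V^{pr}$ for all $r$. Moreover $F_Z^*\Gr^r\cong\Gr^{pr}$ for all $r\in\bZ_{(p)}$, in particular whenever $\Gr^r\ne0$.
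\item $\Gr^0M$ is an lfgu module on $Z$.
\item On a chart, $\partial_t^{[a]}V^r\subset V^{r-a}$, and $t:\Gr^r\to\Gr^{r+1}$ is bijective for $r\ne-1$.
\item $\mI V^r=V^{r+1}$ for $r>-1$, and for all $r$ if $M=j_*j^*M$.
\end{enumerate}
\end{thm}
\begin{proof}
By \ref{unique} it suffices to work on a chart. Choose $N$ as in \ref{reduction}, and filter $M_N$ as in \ref{integral}. The group $\mu_N$ acts on $M_N$ by $s\mapsto\zeta s$. It preserves the filtration, and its invariants are $M$. Put
$$V^rM=(V^{Nr}M_N)^{\mu_N}.$$
Taking invariants is exact, so $\Gr^rM=(\Gr^{Nr}M_N)^{\mu_N}$. Axioms (V1) and (V3) follow, and (V4) follows from \eqref{kummer}. The lattice $L(M_N)$ is finitely generated over the ring $\Dl$ of $X$, and $V^0M$ is a direct summand of it. This gives (V2).

1. The inclusion comes from $M_N$. Frobenius sends the $\chi$-eigenspace of $\mu_N$ to the $\chi^p$-eigenspace, and $\chi\mapsto\chi^p$ permutes the characters. So the isomorphisms of \ref{integral} restrict to invariants, which treats $r\in\frac1N\bZ$. For other $r\in\bZ_{(p)}$ both sides vanish.

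2. By the same argument, $\Gr^0M$ is a direct summand of the lfgu module $i^*L(M_N)$.

3. Since $\partial_t^{[a]}t^a\in\Dl$, one has $\partial_t^{[a]}V^c\subset V^{c-a}$ for integers $c\ge a$. For large $c$ this gives a map $V^r/V^c\to M/V^{r-a}$, which lowers exponents by $a$. It vanishes by the comparison of exponents in \ref{unique}.

Now let $r\in\bZ_{(p)}$ with $r\neq-1$. Choose $q$ such that $r\equiv a \pmod q$ with $0\le a<q-1$. Then $\epsilon_a$ and $\epsilon_{a+1}$ act as the identity on $\Gr^r$ and $\Gr^{r+1}$ respectively. By \ref{morita}(1), $t^a\partial_t^{[a+1]}$ induces an inverse of $t$. For $r\notin\bZ_{(p)}$ both sides vanish.

4. The first claim follows from part 3 and (V3). If $M=j_*j^*M$, then $V^aM_N=s^aL(M_N)$ for all $a\in\bZ$, which gives the second.
\end{proof}

Following \cite{Sta}, a crystal on $U$ is \emph{tame} if it is trivialized, Zariski locally on $X$, by a finite cover tamely ramified along $Z$.

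\begin{pro}\label{tamepro} Let $E$ be an lfgu module on $U$, and let $M=j_*E$. Then $V^0M$ is $\mO_X$-coherent if and only if $E$ is a tame crystal. In that case the $V$-filtration is Stadnik's super-specializing filtration.
\end{pro}
\begin{proof}
Work on a chart. Recall that crystals correspond to local systems \cite[4.1.1]{Ka}. Suppose $E$ is tame. By Abhyankar's lemma and purity \cite[X, XIII]{SGA1}, its pull back extends to a crystal on some $X_N$. This crystal is $L(M_N)$ by \ref{shear}, so $V^0M$ is coherent. The filtration is then separated along $Z$ by Krull's theorem. By \ref{mainthm} it is super-specializing, and such filtrations are unique \cite[\S3.2]{Sta}.

Conversely, suppose $V^0M$ is coherent. Then so is $V^{-1}M=t^{-1}V^0M$, and hence so is $L(M_N)=\bigoplus_{a<N}s^aV^{-a/N}M$, for $N$ as in \ref{reduction}. This crystal is trivialized by a finite \'etale cover of $X_N$, which is a tamely ramified cover of $X$.
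\end{proof}

\section{The nearby and vanishing cycles functors}

In this section $Z$ is the zero fibre of a smooth function $t:X\to\bA^1$, and all charts have $t$ as first coordinate.

\subsection{Definition}

\subsubsection{The functors of Grothendieck and Deligne}

For a bounded complex $P$ of \'etale $\bF_p$-sheaves, the nearby and vanishing cycles of \cite[XIII]{SGA7} form a triangle $i^{-1}P\to R\Psi P\to R\Phi P$. Put $\psi=R\Psi[-1]$ and $\phi=R\Phi[-1]$. The tame versions $\psi^{\rm t}$ and $\phi^{\rm t}$ use the tame closure of the local field of $\bA^1$ at $0$ in place of its separable closure. From the definitions,
\begin{equation}\label{formal}
\psi P=\phi(j_!j^{-1}P),\qquad \phi(i_*Q)=Q,\qquad \phi P=\phi(P_C).
\end{equation}
On $X_C$ the fibre of $i^{-1}P_C\to i^{-1}Rj_*j^{-1}P_C$ is $i^!P_C$. \'Etale cohomology commutes with cofiltered limits of quasi-compact separated schemes along affine maps. Hence, for $z\in Z$,
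\begin{equation}\label{limit}
H^m_{\bar z}(\phi P)=\varinjlim_C H^m_{\bar z}(i^!P_C),
\end{equation}
where the function fields of the coverings are embedded in the separable closure. The same formulas hold for the tame functors, with only Kummer coverings allowed.

\subsubsection{The functors for unit $F$-modules}

Wild base change can make $L(M)$ smaller. The next theorem shows that this happens only finitely often.

\begin{thm}\label{stablethm} For every lfgu module $M$ there is a covering $C$ such that $L(M_{C'})=\pi^*L(M_C)$ for every map of coverings $\pi:C'\to C$ over $\bA^1$. For such a $C$, the $V$-filtration of $M_C$ has only integer jumps, and $V^0M_C=L(M_C)$.
\end{thm}

Such a covering will be called \emph{stable} for $M$.

\begin{proof}
A covering that dominates a stable one is stable, and finitely many coverings are dominated by a single one. So one may work on a chart.

Let $T$ be a torsion lfgu module on $X_C$, and let $\pi$ have ramification index $m$. By flatness $(\pi^*T)[s]=k[s']/(s'^m)\otimes_kT[s]$. Therefore $(\pi^*T)[s']\cong T[s]$, and $\ell(\pi^*T)=\ell(T)$.

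Put $T_C=M_C/L(M_C)$ and $\overline L_C=L(M_C[1/s])$. By \ref{minimal} there is an exact sequence
$$(M_{\rm tors})_C\to T_C\to M_C[1/s]/\overline L_C.$$
The kernel of $s$ on the last term is isomorphic to $\overline L_C/s\overline L_C$. By \ref{bound}, applied to $M[1/t]$,
$$\ell(T_C)\le\ell(M_{\rm tors})+h$$
for every $C$. Choose $C$ with $\ell(T_C)$ maximal. By minimality $L(M_{C'})\subset\pi^*L(M_C)$, which gives a surjection $T_{C'}\to\pi^*T_C$. Since $\ell(T_{C'})\le\ell(T_C)=\ell(\pi^*T_C)$, it is bijective. So $C$ is stable.

Finally, let $C'$ be given by $s'^N=s$, with $N$ as in \ref{reduction} for $M_C$. By the construction in \ref{mainthm}, $V^0M_C=L(M_{C'})^{\mu_N}=L(M_C)$. So $L(M_C)$ is a lattice, and \ref{integral} describes the filtration.
\end{proof}

\begin{df} For a stable covering $C$, define lfgu modules on $Z$ by
$$\Psi(M)=(\Gr^0M_C,\,F),\qquad \Phi(M)=(\Gr^{-1}M_C,\,s^{p-1}F).$$
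Define also
$$\Psi^{\rm t}(M)=\bigoplus_{0\le r<1}\Gr^rM,\qquad \Phi^{\rm t}(M)=\bigoplus_{-1\le r<0}\Gr^rM.$$
On the last two, Frobenius is $F$ followed by the power of $t$ that returns the index to the given interval. This makes sense by \ref{mainthm}(3).
\end{df}

Thus $\Psi(M)=i^*L(M_C)$ and $i_+\Phi(M)=M_C/L(M_C)$. By stability, neither depends on $C$. By \ref{minimal}, multiplication by $s^{-1}$ identifies $\Psi(M)$ with $\Phi(j_*j^*M)$. One may take $C$ to be an open subset of a Galois cover of the line, preserved by the inertia group of its marked point. That finite group then acts on $\Psi(M)$ and $\Phi(M)$.

Let $N$ be as in \ref{reduction} on each chart of a finite cover. The isomorphisms of \ref{integral}, given on $\Gr^rM$ by $s^{-Nr}$ and $s^{-Nr-1}$ respectively, identify the summands above with the distinct $\mu_N$-eigenspaces of $\Gr^0M_N$ and $\Gr^{-1}M_N$. They respect the Frobenius maps. So
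\begin{equation}\label{tameid}
\Psi^{\rm t}(M)=i^*L(M_N),\qquad i_+\Phi^{\rm t}(M)=M_N/L(M_N).
\end{equation}
An element $\zeta\in\mu_N$ acts on the summand $\Gr^rM$ of $\Psi^{\rm t}(M)$ by $\zeta^{-Nr}$.

\subsection{Comparison under the Riemann-Hilbert correspondence}

\begin{lem}\label{vanish} If $M$ is lfgu and $L(M)=M$, then $i^!\Sol M\in\pD^{\ge1}$.
\end{lem}
\begin{proof}
Let $z\in Z$ lie in the chart $\Spec R$, and put $\delta=\dim\overline{\{z\}}$. Let $A$ be the strict henselization of $\mO_{X,z}$. It is regular of dimension $d-\delta$, so its only nonzero local cohomology module is $J=H^{d-\delta}_{\mathfrak m}(A)$. This is a torsion unit $F$-module over $R$.

A root of $M$ has a finite resolution by finitely generated projective $R$-modules, and $R[F]$ is flat as a right $R$-module. By \ref{facts}(2), $M$ has a finite resolution by modules $R[F]\otimes_RW_a$, with each $W_a$ finitely generated and projective. So $\Sol(M)[-d]$ is represented by a bounded complex whose terms are the \'etale sheaves attached to the duals $W_a^\vee$. \'Etale and Zariski local cohomology agree for these sheaves. Taking local cohomology term by term gives
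$$H^m_{\bar z}(i^!\Sol M)=H^m_{\bar z}(\Sol M)=\mathrm{Ext}^{m+\delta}_{R[F]}(M,J).$$
This vanishes for $m<-\delta$. It also vanishes for $m=-\delta$: the kernel of a map $M\to J$ is a unit submodule with torsion quotient, so it is all of $M$.
\end{proof}

\begin{thm}\label{compthm} Let $M$ be any lfgu module and let $P=\Sol M$. The complexes $\psi P$, $\phi P$, $\psi^{\rm t}P$ and $\phi^{\rm t}P$ lie in $\pD^{\ge0}$. There are natural isomorphisms, compatible with monodromy,
\begin{align*}
\pH^0\psi P&\cong\Sol_Z\Psi(M),&\pH^0\phi P&\cong\Sol_Z\Phi(M),\\
\pH^0\psi^{\rm t}P&\cong\Sol_Z\Psi^{\rm t}(M),&\pH^0\phi^{\rm t}P&\cong\Sol_Z\Phi^{\rm t}(M).
\end{align*}
In particular these four perverse sheaves are constructible, and inertia acts on them through a finite quotient. The inertia invariants of $\pH^0\psi^{\rm t}P$ are $\Sol_Z(\Gr^0M)$.
\end{thm}
\begin{proof}
Let $C$ be stable, and put $L=L(M_C)$. Apply $\Sol$ and then $\phi$ to the sequence $0\to L\to M_C\to i_+\Phi(M)\to0$. By \ref{rh} and \eqref{formal}, this gives a distinguished triangle
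$$\Sol_Z\Phi(M)\longrightarrow\phi P\longrightarrow\phi(\Sol L).$$
For every $\pi:C'\to C$, the module $\pi^*L=L(M_{C'})$ satisfies the hypothesis of \ref{vanish}. By \eqref{limit}, $\phi(\Sol L)\in\pD^{\ge1}$. The first term of the triangle is perverse, so the claims for $\phi$ follow. Applying them to $j_*j^*M$ gives the claims for $\psi$.

For the tame functors use \eqref{tameid}. The pull back of $L(M_N)$ to a further Kummer covering $X_{N'}$ is both a unit submodule and a lattice. So it equals $L(M_{N'})$ by \ref{shear}, and the same argument applies.

The sequence used is functorial in $M$, and it is equivariant when the covering is chosen Galois. This gives naturality and compatibility with monodromy. Finally, $\mu_N$ has order prime to $p$, and the invariant summand of $\Psi^{\rm t}(M)$ is $\Gr^0M$.
\end{proof}

\begin{rem} Suppose $P|_U=\mathcal{L}[d]$ for a local system $\mathcal{L}$. Objects of $\pD^{\ge1}$ on $Z$ have no cohomology sheaves in degrees $\le1-d$. So the cohomology sheaves of $\Sol_Z\Psi(M)$ and $\Sol_Z\Psi^{\rm t}(M)$ in degree $1-d$ are the underived nearby cycles and the underived tame nearby cycles of $\mathcal{L}$. For tame $\mathcal{L}$, taking invariants recovers the comparison theorem of \cite{Sta}.
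\end{rem}

\begin{rem}\label{graph} Let $f:X\to\bA^1$ be an arbitrary function, with graph $\Gamma:X\to X\times\bA^1$. Nearby and vanishing cycles commute with direct image along closed immersions. So \ref{compthm}, applied to $\Gamma_+M$ and the second projection, computes $\pH^0$ of the nearby and vanishing cycles of $\Sol M$ along $f$.
\end{rem}

\begin{rem}\label{nonconstr} It is well known that $R\Psi$ does not preserve constructibility for $p$-torsion coefficients (see the introduction of \cite{St1}). So no bounded complex of lfgu modules can describe all of it. For example, take $X=\Spec k[t,x]$. The stalk of $R^1\Psi(\bF_p)$ at the origin is $B/(F-1)B$, where $B=\varinjlim\mO^{sh}_{X_C,0}[1/s]$. Suppose $g^p-g=u(x)/t$ with $g\in B$ and $0\neq u\in k[x]$. Comparing leading terms in $s$ shows that $u$ is a $p$-th power in $\mO^{sh}_{Z,0}$. So the classes of $x^a/t$ with $p\nmid a$ are linearly independent.
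\end{rem}

\section{Applications to families}

Theorem \ref{stablethm} concerns one function at a time. This section proves a version for a base of any dimension. Let $f:X\to S$ be smooth of relative dimension $n$, with $S$ smooth and connected. Let $\bD_{X/S}\subset\bD$ be the ring of $\mO_S$-linear operators. An alteration is a proper, surjective, generically finite morphism of integral varieties.

\subsection{A proper moduli stack}

Fix $h,m\ge1$. Let $\mY$ be the $k$-stack of vector bundles $\Lambda$ of rank $h$ equipped with $m$ linear maps $\gamma_b:\Lambda\to F^*\Lambda$ whose images generate $F^*\Lambda$.

\begin{lem}\label{proper} There is a proper $k$-scheme $\Pi$ with a finite surjective map to $\mY$.
\end{lem}
\begin{proof}
Let $GL_h$ act on $m$-tuples of $h\times h$ matrices by $\gamma_b\mapsto g^{(p)}\gamma_bg^{-1}$, where $g^{(p)}$ is the entrywise $p$-th power. Then $\mY=[Y/GL_h]$, where $Y$ is the open set of jointly surjective tuples.

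Linearize by the character $\det^{p-1}$. King's form of the Hilbert-Mumford criterion \cite[2.5]{Ki} reads as follows. A tuple is semistable if and only if $\sum w_a\ge0$ for every nontrivial one-parameter subgroup, with weights $w_a$, under which it has a limit. It is stable if and only if all these inequalities are strict. In a basis that diagonalizes the subgroup, the limit exists exactly when
$$(\gamma_b)_{ac}\ne0\ \Longrightarrow\ pw_a\ge w_c.$$

Let $\gamma\in Y$ have a limit, and choose $a$ with $w_a$ minimal. Some $(\gamma_b)_{ac}$ is nonzero, so $pw_a\ge w_a$. Thus all weights are nonnegative, and $\gamma$ is stable. If $\gamma\notin Y$, a change of basis makes the first row of every $\gamma_b$ vanish. The weights $(-1,0,\dots,0)$ then show that $\gamma$ is not semistable.

So $Y$ is both the stable and the semistable locus. Scalars act with weight $p-1$, so the invariant polynomials are constant and the quotient $Y/\!/GL_h$ is projective. The action on the stable locus is proper \cite[Cor.~2.5]{GIT}, so $\mY$ has finite diagonal. The map $\mY\to Y/\!/GL_h$ is universally closed \cite{Al}. Hence $\mY$ is proper. Finally, a stack of finite type with quasi-finite diagonal admits a finite surjection from a scheme \cite[2.7]{EHKV}.
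\end{proof}

\subsection{Potentially good reduction}

\begin{df} An lfgu module $L$ on $X$ is \emph{good over $S$} if it is flat over $S$ and locally finitely generated over $\bD_{X/S}$.
\end{df}

The action of $\bD_{X/S}$ is $\mO_S$-linear and compatible with base change. So goodness is preserved by every base change to a smooth variety. If $Z$ is the preimage of a smooth divisor of $S$, then $\bD_{X/S}\subset\Dl$, and a good module $L$ is a lattice in itself. By \ref{shear} and \ref{integral}, its $V$-filtration along every such $Z$ is the $\mI$-adic one.

\begin{thm}\label{goodthm} Let $M$ be any lfgu module on $X$. There are an alteration $S'\to S$ with $S'$ smooth, a dense open set $S^\circ\subset S'$, and a module $L$ on $X'=X\times_SS'$ that is good over $S'$ and agrees over $S^\circ$ with the pull back of $M$. For given $S'$, such an extension is unique.
\end{thm}
\begin{proof}
Write $K'=k(S')$, and regard the generic fibre $M_{K'}$ as a quasi-coherent sheaf on $X'$. A good extension embeds in it by flatness. Conversely, an lfgu submodule of $M_{K'}$ that spans it over $K'$ agrees with the pull back of $M$ over a dense open set, by finite generation over $\mO_{X'}[F]$.

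\emph{Uniqueness.} Let $L_1,L_2\subset M_{K'}$ be two good extensions. Locally $L_1$ is finitely generated over $\bD_{X'/S'}$, so $gL_1\subset L_2$ for a nonzero function $g$ on $S'$. Then $L_1/(L_1\cap L_2)$ is a $\bD$-module killed by $g$. It is zero, because the ring of differential operators of a smooth affine domain is simple. By symmetry, $L_1=L_2$.

Finitely many alterations are dominated by a smooth one \cite{dJ}. By uniqueness, existence is therefore a local question on $X$. So assume that $X$ is affine, with relative \'etale coordinates $x_1,\dots,x_n$.

\emph{A point of $\mY$.} Let $\overline K$ be an algebraic closure of $k(S)$. Apply \ref{anderson} to $M_{\overline K}$ with the coordinates $x$. Replacing $H$ by $\sum_b\kappa_bH$ preserves the conclusion of that lemma, so one may assume $H=\sum_b\kappa_bH$. If $H=0$, take $L=0$. Otherwise the maps
$$\gamma_b=F\circ\kappa_b:H\to F(H)=F^*H$$
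are $\overline K$-linear and jointly surjective. They define a point of $\mY(\overline K)$, with $h=\dim H$ and $m=p^n$.

Lift this point to the scheme $\Pi$ of \ref{proper}. The closure of its image in $S\times\Pi$ is an alteration of $S$. This alteration carries a vector bundle $\Lambda$ with maps $\gamma_b$, and there is a compatible isomorphism $\Lambda\otimes\overline K\cong H$. Pass to a smooth alteration $S'$ of it, with $K'\subset\overline K$ so large that $\Lambda\subset M_{K'}$. Then every local section $u$ of $\Lambda$ satisfies
\begin{equation}\label{expand}
u=\sum_bx^b\gamma_b(u),
\end{equation}
and the elements $\gamma_b(u)$ generate the $\mO_{S'}$-module $\mO_{S'}F(\Lambda)$.

\emph{Flatness.} Let $W=\mO_{X'}\Lambda\subset M_{K'}$, a coherent module. A further alteration replaces $W$ by its pull back modulo torsion over the base. By Raynaud-Gruson flattening \cite[5.2.2]{RG}, followed by \cite{dJ}, one may assume that $W$ is flat over the smooth variety $S'$.

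By \eqref{expand}, $W\subset F^*W$. So $L=\bigcup_eF^{e*}W$ is an lfgu submodule of $M_{K'}$. It spans $M_{K'}$, because its span over $\overline K$ contains every $H_e$. The Frobenius of $X'$ is the composite of the flat relative Frobenius with the base change of the Frobenius of $S'$. Hence each $F^{e*}W$ is flat over $S'$, and so is $L$.

\emph{Finite generation.} Put $L'=\bD_{X'/S'}\Lambda\subset L$. The operator that extracts the coefficient of $x^b$ over $\mO_{S'}\mO_{X'}^p$ lies in $\bD_{X'/S'}$. By \eqref{expand} it sends $u$ to $\gamma_b(u)$. So $F(\Lambda)\subset L'$. By \eqref{frob}, $F(a\partial_x^{[b]}u)=a^p\partial_x^{[pb]}F(u)$, and therefore $F(L')\subset L'$. Thus $L'$ contains every $F^{e*}W$, and $L'=L$.
\end{proof}

\begin{cor} Let $C\to S'$ be a map from a smooth connected curve whose image meets $S^\circ$. Let $o\in C$ be a closed point with image $y$. Then the module $\Psi(M_C)$, formed along the fibre over $o$, is the restriction of $L$ to the fibre $X'_y$. In particular it depends only on $y$, and not on the curve.
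\end{cor}
\begin{proof}
Shrink $C$ so that $C\setminus\{o\}$ maps into $S^\circ$ and a parameter at $o$ is an \'etale coordinate with no other zero. The modules $M_C$ and $L_C$ agree away from the fibre over $o$, so $\Psi(M_C)=\Psi(L_C)$ by \ref{minimal}. Every base change of $L_C$ is good, hence equal to its own minimal submodule. So $\Psi(L_C)=i^*L_C$.
\end{proof}

\end{document}
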